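\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\CC}{\mathbb C}
\newcommand{\FF}{\mathbb F}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cC}{\mathcal C}
\newcommand{\dD}{\mathcal D}
\newcommand{\hH}{\mathcal H}
\newcommand{\lL}{\mathcal L}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ker}{\operatorname{Ker}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\rk}{\operatorname{rk}_{\CC}}
\newcommand{\discsym}{\operatorname{disc-sym}}
\newcommand{\ov}{\overline}

\title[Large abelian group actions and toral rank]
{Large finite abelian group actions and the toral rank of closed manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a weakly Lefschetz cohomologically symplectic manifold. We define an explicit integer $N$ from the cohomology ring of $X$, and we show that if $(\ZZ/m)^k$ acts freely on $X$ and $m$ does not divide $N$, then $H^*(T^k;\QQ)$ is a tensor factor of the algebra $H^*(X;\QQ)$.

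For an arbitrary closed connected manifold $X$, we show that a free action of $(\ZZ/m)^k$ with $m$ large forces $k\leq\rk(X)$, the toral rank of the complex Sullivan model of $X$. It follows that, for simply connected spaces, Halperin's toral rank conjecture is equivalent to the large $m$ form of Carlsson's.

We also show that the discrete degree of symmetry of every closed connected $n$-manifold $X$ is at most $(n+\rk(X))/2\leq n$. If it equals $n$, then $X$ has the integral cohomology ring of $T^n$, and it is homeomorphic to $T^n$ provided $\pi_1(X)$ is residually finite.
\end{abstract}

\maketitle

\section{Introduction}

Following Mundet i Riera \cite{Mu2025}, we call a closed connected orientable topological manifold $X$ of dimension $n\geq 1$ {\it weakly Lefschetz cohomologically symplectic} (WLS) if, for some $\Omega\in H^2(X;\RR)$, the subalgebra generated by $H^1(X;\RR)$ and $\Omega$ contains all classes of degrees $n-1$ and $n$. The main examples are compact connected Kaehler manifolds and, more generally, the $c$-symplectic manifolds of Lefschetz type of Lupton and Oprea \cite{LO}.

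The paper \cite{Mu2025} bounds $k$ when $(\ZZ/m)^k$ acts on a WLS manifold and $m$ is large, both for nearly free actions and for effective ones. We first give a stronger and explicit form of its main theorem. We then prove bounds for both kinds of action on all closed connected manifolds. These contain the bounds of \cite{Mu2025} as special cases.

\subsection{An explicit form of Carlsson's inequality for WLS manifolds}

Carlsson \cite{Ca} conjectured that a finite complex $X$ with a free action of $(\ZZ/p)^k$ satisfies $\sum_j b_j(X;\FF_p)\geq 2^k$. Halperin's toral rank conjecture \cite{Hal85} predicts that $\sum_j b_j(X;\QQ)\geq 2^k$ when the torus $T^k$ acts with finite stabilizers.

A recent preprint of VandeBogert \cite{V} proves Carlsson's conjecture for $p=2$. It also announces, as joint work with Walker, the lower bound $p^{k/(p-1)}$ for every $p$; this bound tends to $1$ as $p$ grows. For odd $p$ the version of the conjecture for chain complexes is false, by Iyengar and Walker \cite{IW}.

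For large groups, the two results closest to ours are the following. Hanke \cite{Hanke} showed that if $(\ZZ/p)^k$ acts freely on a product of spheres $X$ and $p>3\dim X$, then $k$ is at most the number of odd dimensional factors. Mundet i Riera \cite[Theorem 1.2]{Mu2025} showed that if $X$ is WLS, $(\ZZ/p^e)^k$ acts on $X$ with stabilizers of order at most $C$, and $p^e\geq C'(X,C)$, then some map $X\to T^k$ is injective in cohomology. His constant $C'$ comes from an argument by contradiction, which gives no estimate for it.

Let $e(X)$ be the largest $k$ for which there is an isomorphism of graded algebras
$$H^*(X;\QQ)\simeq H^*(T^k;\QQ)\otimes B$$
for some $B$. In Subsection \ref{ss:constants} we attach to each WLS manifold a positive integer $N(X)$, given by an explicit formula and depending only on the ring $H^*(X;\ZZ)$.

\begin{theorem}\label{thm:WLS}
Let $X$ be an $n$-dimensional WLS manifold. Suppose that $(\ZZ/m)^k$ acts on $X$, and that the positive integer $c$ annihilates every stabilizer. If $m$ does not divide $N(X)\,c^{[n/2]+1}$, then $k\leq e(X)$.
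\end{theorem}

If $k\leq e(X)$, then suitable multiples of $k$ of the exterior generators define a map $X\to T^k$ which is injective in cohomology. So we recover \cite[Theorem 1.2]{Mu2025}, with $C'=N(X)(C!)^{[n/2]+1}+1$.

The new conclusion is strictly stronger. That of \cite{Mu2025} amounts to $k\leq\tau(X)$, where $\tau(X)$ is the maximal length of a nonzero product of classes in $H^1(X;\QQ)$. If $X$ is the product of $T^2$ with any number of closed orientable surfaces of genus $2$, then $\tau(X)=\dim X$, whereas $e(X)=2$ (see the comment after Lemma \ref{lemma:split}).

Taking $c=1$ we get:

\begin{corollary}
If $(\ZZ/m)^k$ acts freely on a WLS manifold $X$ and $m\nmid N(X)$, then $\sum_jb_j(X;\QQ)$ is a positive multiple of $2^k$. In particular, $X$ satisfies Carlsson's conjecture at every prime not dividing $N(X)$.
\end{corollary}

\subsection{Removing the WLS hypothesis}

The conclusion $k\leq e(X)$ fails for general manifolds, already for $S^3$. Its replacement comes from rational homotopy theory.

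By a cdga we mean a commutative differential algebra graded in nonnegative degrees. For a connected space $X$, let $\rk(X)$ be the largest $k$ for which Sullivan's algebra $A_{PL}(X;\CC)$ is quasi-isomorphic to a cdga
\begin{equation}\label{eq:model}
B\otimes\Lambda(y_1,\dots,y_k),\qquad \deg y_j=1,\quad dy_j=t_j\in B^2,
\end{equation}
where $B$ is a cdga over $\CC$ with $\dim H^*(B)<\infty$. This is Halperin's algebraic description of the toral rank \cite{Hal85}, with $\CC$ in place of $\QQ$; the algebra $B$ plays the role of the orbit space.

The next theorem applies to compact Euclidean neighborhood retracts (ENRs), and so to all closed topological manifolds and all finite complexes. Nothing is assumed about the fundamental group.

\begin{theorem}\label{thm:general}
Let $X$ be a compact connected ENR. For every $C$ there is a $C'$ such that, if $m\geq C'$ and $(\ZZ/m)^k$ acts on $X$ with stabilizers of order at most $C$, then $k\leq\rk(X)$.
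\end{theorem}

WLS manifolds satisfy $\rk(X)\leq e(X)\leq\tau(X)$ (Lemma \ref{lemma:rk}), so this also contains \cite[Theorem 1.2]{Mu2025}. Unlike in Theorem \ref{thm:WLS}, we have no estimate for the constant.

\begin{corollary}\label{cor:equivalence}
Let $X$ range over all simply connected compact ENRs. The following are equivalent.
\begin{enumerate}
\item[(H)] Whenever $T^k$ acts on some $X$ with finite stabilizers, $\sum_jb_j(X;\QQ)\geq 2^k$.
\item[(C)] For every $X$ there is a $C$ such that, whenever $m\geq C$ and $(\ZZ/m)^k$ acts freely on $X$, $\sum_jb_j(X;\QQ)\geq 2^k$.
\end{enumerate}
\end{corollary}

We do not prove either statement in general. The next consequence is unconditional.

\begin{corollary}\label{cor:elliptic}
Let $X$ be a simply connected compact ENR such that $\pi_*(X)\otimes\QQ$ is finite dimensional. If $m$ is large enough and $(\ZZ/m)^k$ acts freely on $X$, then
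$$k\leq\dim\pi_{\rm odd}(X)\otimes\QQ-\dim\pi_{\rm even}(X)\otimes\QQ.$$
\end{corollary}

For torus actions this bound is due to Allday and Halperin \cite{AH,Hal77}. Hanke \cite[\S 1]{Hanke} suggested that it should hold for $(\ZZ/p)^k$ with $p$ large, and the corollary confirms this in the simply connected case. It gives the inequality in (C) for every simply connected closed manifold with the rational homotopy type of a product of spheres, for example a simply connected compact Lie group. Note that $m$ may be a high power of a small prime.

As explained in \cite[\S 1]{Hanke}, Browder found free actions of $(\ZZ/p)^k$ on products of spheres, for all large $p$, which do not extend to $T^k$. This does not conflict with Theorem \ref{thm:general}, whose proof produces only the algebra (\ref{eq:model}).

\subsection{Discrete degree of symmetry}

For a closed manifold $X$, the number $\discsym(X)$ is the largest $r\geq 0$ such that $(\ZZ/m)^r$ acts effectively on $X$ for arbitrarily large $m$. Mundet i Riera asked whether $\discsym(X)\leq n$ for all closed connected $n$-manifolds, and whether equality characterizes $T^n$; see \cite[Question 1.1]{Mu2021} and the survey \cite{Mu2023}.

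The best general bound known to us is $3n/2$ \cite[Theorem 1.2]{Mu2021}. The bound $n$ was known for manifolds with a map of nonzero degree to $T^n$ \cite{Mu2021}, for homology spheres and manifolds of nonzero Euler characteristic \cite{Mu2022}, and in dimensions at most $3$ \cite{Mu2023}. For WLS manifolds, \cite[Theorem 1.6]{Mu2025} gives the bound $(n+\tau(X))/2$, and identifies $X$ with a torus when $\discsym(X)=n$ and $\pi_1(X)$ is virtually solvable.

\begin{theorem}\label{thm:discsym}
Let $X$ be any closed connected topological $n$-manifold.
\begin{enumerate}
\item We have $\discsym(X)\leq (n+\rk(X))/2\leq n$.
\item If $\discsym(X)=n$, then $H^*(X;\ZZ)\simeq H^*(T^n;\ZZ)$ as rings, the universal abelian cover of $X$ is acyclic, and every finite quotient of $\pi_1(X)$ is abelian.
\item If $\discsym(X)=n$ and $\pi_1(X)$ is residually finite, or more generally residually virtually solvable, then $X$ is homeomorphic to $T^n$.
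\end{enumerate}
\end{theorem}

This settles the first question. We leave the second one open for the fundamental groups not covered by (3).

By \cite[Lemma 2.7]{Mu2021}, it follows that every finite abelian group acting effectively on $X$ has a subgroup generated by $n$ elements whose index is bounded in terms of $X$. For WLS manifolds, (1) lowers the bound of \cite{Mu2025} to $(n+e(X))/2$.

The first inequality in (1) is sharp. Combining it with Lemma \ref{lemma:rk}(2) and the standard linear torus actions, we obtain for $n_1,\dots,n_a\geq 2$
$$\discsym(S^{n_1}\times\dots\times S^{n_a})=\sum_j\left[\frac{n_j+1}{2}\right].$$

\subsection{Polynomial coefficients}

The proof of Theorem \ref{thm:discsym} leads to free actions on quotients of fixed point sets. These spaces vary with the action, and the group may act nontrivially on their mod $p$ cohomology. So the theorem of Carlsson and Baumgartner \cite[Theorem 1.4.14]{AP} on cohomologically trivial free actions, which is used in \cite{Mu2021}, does not apply to them. We prove the following substitute.

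\begin{theorem}\label{thm:free}
For any $k,n,b$ there is a $Q$ with the following property. Let $q\geq Q$ be a power of a prime $p$. Let $Y$ be a nonempty compact metrizable space with $\dim Y\leq n$ and $\dim H^*(Y;\FF_p)\leq b$. If $(\ZZ/q)^k$ acts freely on $Y$, then $H^j(Y;\FF_p)\neq 0$ for some $j\geq k$.
\end{theorem}

Theorems \ref{thm:general} and \ref{thm:free} rest on the same observation. The mod $m$ cohomology of $(\ZZ/m)^k$ differs from that of $BT^k$ by $k$ generators of degree one. In the limit $m\to\infty$ these disappear if one takes polynomial functions on $\ZZ^k$ as coefficients.

The idea of discarding these generators is due to Hanke \cite[\S 2]{Hanke}, who divides them out of a model obtained from tame homotopy theory and a Postnikov tower. We reach characteristic zero instead by a variant of the familiar ultraproduct construction, which needs no nilpotency assumption.

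\subsection{Contents}
In Section \ref{s:derivations} we estimate the image and the kernel of the rotation morphism. Sections \ref{s:general} and \ref{s:free} prove Theorems \ref{thm:general} and \ref{thm:free}. The other results are deduced in Section \ref{s:main}.

\subsection{More notation}
Actions are continuous, and they are effective only when we say so. Abelian groups are written additively, $G[m]$ is the $m$-torsion of $G$, and $T^k=\RR^k/\ZZ^k$. We use sheaf cohomology, with integer coefficients by default. It agrees with singular cohomology on ENRs and their Borel constructions.

Let a finite group $G$ act on a compact metrizable space $X$, with Borel construction $X_G$. We use two standard facts. First, $\dim X/G\leq\dim X$ \cite[\S 1.12]{En}. Second, there is a Leray spectral sequence \cite[Chap.~IV]{Bo}
\begin{equation}\label{eq:Leray}
H^u(X/G;\mathcal R^v)\Longrightarrow H^{u+v}(X_G),
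\end{equation}
in which $\mathcal R^0=\ZZ$ and the stalk of $\mathcal R^v$ at the orbit of $x$ is the group cohomology $H^v(G_x)$.

\section{Derivations and the rotation morphism}\label{s:derivations}

Let $X$ be a closed connected $n$-manifold, and let $\ov H$ be the ring $H^*(X)$ modulo torsion. Unless stated otherwise, derivations have degree $-1$. The derivations of $\ov H$ form the kernel of
$$\Delta:\Hom^{-1}(\ov H,\ov H)\to\Hom^{-1}(\ov H\otimes\ov H,\ov H),$$
$$(\Delta F)(a\otimes b)=F(ab)-F(a)b-(-1)^{|a|}aF(b).$$
Let $\dD\leq\Hom(H^1(X),\ZZ)$ be the group of their restrictions to $H^1(X)$. For a field $K$ of characteristic zero, $\dD\otimes K$ is then the space of restrictions to $H^1(X;K)$ of the derivations of the $K$-algebra $H^*(X;K)$.

\subsection{Splitting off an exterior algebra}
The next lemma is a standard piece of algebra; for its role in torus actions compare \cite{LO}.

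\begin{lemma}\label{lemma:split}
The rank of $\dD$ is $e(X)$.
\end{lemma}
\begin{proof}
If $H^*(X;\QQ)=\Lambda(\alpha_1,\dots,\alpha_k)\otimes B$ with $\deg\alpha_j=1$, then the derivations $\partial/\partial\alpha_j$ show that the rank is at least $k$.

Conversely, let $H$ be a graded commutative $\QQ$-algebra with elements $\alpha_1,\dots,\alpha_k$ of degree one and derivations $D_1,\dots,D_k$ such that $D_i\alpha_j=\delta_{ij}$. We prove by induction on $k$ that $\Lambda(\alpha_1,\dots,\alpha_k)$ is a tensor factor of $H$.

The operator $D_1^2$ is a derivation of degree $-2$ which kills $\alpha_1$. Hence $D:=D_1-\alpha_1D_1^2=D_1\circ\alpha_1\circ D_1$ is a derivation with $D\alpha_1=1$ and $D^2=0$. The identity $a=D(\alpha_1a)+\alpha_1Da$ gives $H=\Lambda(\alpha_1)\otimes\Ker D$. Now $\Ker D\simeq H/\alpha_1H$, and $D_2,\dots,D_k$ descend to this quotient, so the induction hypothesis applies to it.
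\end{proof}

If $\alpha,\beta\in H^1(X;\QQ)$ are linearly independent and $\alpha\beta=0$, then the Leibniz rule shows that every derivation kills $\alpha$ and $\beta$. This gives $e(X)=2$ in the example after Theorem \ref{thm:WLS}.

\subsection{The constant $N(X)$}\label{ss:constants}
Define the following positive integers.
\begin{itemize}
\item $\mu$ is the least common multiple of the orders of the finite order automorphisms of the graded group $H^*(X)$. It is finite by Minkowski's lemma, because $H^*(X)$ is finitely generated (see \cite[\S 3.3]{Mu2025}).
\item $\epsilon$ is the exponent of the torsion of $H^*(X)$.
\item $\sigma$ is the exponent of the torsion of the cokernel of $\Delta$.
\item $l$ is the least common multiple of $1,2,\dots,[(n+1)/2]$.
\end{itemize}

Suppose that $X$ is WLS. The condition on $\Omega$ is open and invariant under scaling. So there are a class $\lambda\in H^2(X)$ and an integer $\delta\geq 1$ such that the subring of $\ov H$ generated by $H^1(X)$ and $\lambda$ contains $\delta\ov H^{n-1}$ and $\delta\ov H^n$. Fix such a pair with $\delta$ minimal, write $h=[n/2]$, and set
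$$N(X):=\mu\,\epsilon\,\sigma\,\delta\,(l\delta)^h.$$

\subsection{The image of the rotation morphism}
Let $G$ be a finite abelian group with $mG=0$, acting on $X$ and trivially on $H^*(X)$. The Serre spectral sequence of $X_G\to BG$ has a differential
$$d_2:H^1(X)\to H^2(G)=\Hom(G,\QQ/\ZZ)=\Hom(G,\ZZ/m).$$
Its transpose
$$\rho:G\to\Hom(H^1(X),\ZZ/m)$$
is the {\it rotation morphism} of \cite{Mu2025}.

Given $g\in G$, let $\ZZ/m$ act on $X$ through $1\mapsto g$. In the spectral sequence of this action, multiplication by the canonical generator of $H^2(\ZZ/m)$ identifies $E_2^{2,*}$ with $H^*(X)/m$. By multiplicativity, $d_2$ becomes a derivation
$$D_g:H^*(X)\to H^{*-1}(X)/m.$$
By naturality, the restriction of $D_g$ to $H^1(X)$ is $\rho(g)$.

\begin{lemma}\label{lemma:image}
The group $\epsilon\sigma\rho(G)$ is contained in the reduction of $\dD$ modulo $m$. In particular, it can be generated by $e(X)$ elements.
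\end{lemma}
\begin{proof}
The map $\epsilon D_g$ kills torsion, so it induces a derivation $\ov H\to\ov H/m$. Lift this to an additive map $F:\ov H\to\ov H$ of degree $-1$. Then $\Delta F=mw$ for some $w$. The class of $w$ in the cokernel of $\Delta$ is torsion, so $\sigma w=\Delta F'$ for some $F'$. Hence $\sigma F-mF'$ is a derivation of $\ov H$, and its restriction to $H^1(X)$ reduces to $\epsilon\sigma\rho(g)$.
\end{proof}

\subsection{The kernel of the rotation morphism}
The next lemma is a variant of \cite[Theorem 1.10]{Mu2025}, and the passage to the orbit space at the end of its proof is taken from there. The first step is a modular version of Blanchard's argument \cite{Bl}.

\begin{lemma}\label{lemma:kernel}
Suppose that $X$ is WLS and that $c$ annihilates all stabilizers of the action of $G$. If $\rho(g)=0$, then the order of $g$ divides $\delta(l\delta)^hc^{h+1}$.
\end{lemma}
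\begin{proof}
Let $\Gamma$ be the group generated by $g$, and let $o$ be its order. As above, the differential $d_2$ of $X_\Gamma\to B\Gamma$ is a derivation $D:H^*(X)\to H^{*-1}(X)/o$. It vanishes on $H^1(X)$, so every class in $H^1(X)$ extends to $X_\Gamma$.

Let $\beta$ be a product of $n-1-2t\geq 0$ classes of degree one. Then $\beta\lambda^{t+1}=0$ for degree reasons, so
\begin{equation}\label{eq:Blanchard}
0=D(\beta\lambda^{t+1})=\pm(t+1)\,\beta\lambda^t\,D\lambda.
\end{equation}
Since $t+1$ divides $l$, the definition of $\delta$ gives $l\delta\,\eta\,D\lambda=0$ in $H^n(X)/o$ for all $\eta\in H^{n-1}(X)$. The pairing between $\ov H^{n-1}$ and $H^1(X)$ is perfect, so $D(l\delta\lambda)=0$. As $H^3(\Gamma)=0$, the class $l\delta\lambda$ also extends to $X_\Gamma$.

Let $\zeta:X\to X/\Gamma$ be the quotient map. In (\ref{eq:Leray}) we have $\mathcal R^1=0$ and $c\mathcal R^2=0$. Hence the image of $\zeta^*$ contains $H^1(X)$ and $cl\delta\lambda$. This image is a subring, so it contains $\delta(cl\delta)^hH^n(X)$.

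Let $o'$ be the order of the group of homeomorphisms induced by $\Gamma$. Then $o$ divides $co'$. We claim that $\zeta^*H^n(X/\Gamma)\leq o'H^n(X)$ (see \cite[Lemma 4.4]{Mu2021}). Indeed, let $U$ be the open set of points whose orbit has $o'$ elements. By Newman's theorem $X\setminus U$ has empty interior, so it and its orbit space have dimension less than $n$. Thus $H^n_c(U/\Gamma)$ surjects onto $H^n(X/\Gamma)$. The claim follows because $U\to U/\Gamma$ is a covering of oriented manifolds of degree $o'$.

We conclude that $o'$ divides $\delta(cl\delta)^h$, which proves the lemma.
\end{proof}

\section{Proof of Theorem \ref{thm:general}}\label{s:general}

Let $X$ be a compact connected ENR of dimension $n$.

\subsection{The sequence of actions}
For any cdga of the form (\ref{eq:model}), write $B_j=B\otimes\Lambda(y_1,\dots,y_j)$. There are exact Gysin sequences
\begin{equation}\label{eq:Gysin}
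\cdots\to H^{q-2}(B_{j-1})\xrightarrow{t_j}H^q(B_{j-1})\to H^q(B_j)\to H^{q-1}(B_{j-1})\to\cdots.
\end{equation}
If $H^*(B)$ has top degree $u$, it follows that $H^*(B_j)$ has top degree $u+j$. In particular $\rk(X)\leq n$.

If the theorem fails, then by restricting to subgroups we may assume that it fails for $k=\rk(X)+1$. So it suffices to prove the following: if $k$ and $C$ are fixed, $m_i\to\infty$, and each $G_i=(\ZZ/m_i)^k$ acts on $X$ with stabilizers of order at most $C$, then $k\leq\rk(X)$. Replacing $G_i$ by $\mu G_i$, with $\mu$ defined as in Subsection \ref{ss:constants}, we may assume that $G_i$ acts trivially on $H^*(X)$.

Write $T=T^k$ and identify $G_i$ with $T[m_i]$. Let $ET\to BT=(\CC P^\infty)^k$ be the universal bundle. Define
$$M_i=T\times_{G_i}X,\qquad Z_i=ET\times M_i,\qquad Y_i=ET\times_TM_i=X_{G_i}.$$
Then $Y_i\to BT$ is a fiber bundle, and $Z_i\to Y_i$ is the pullback of $ET\to BT$.

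Identify $T/G_i$ with $T$ by multiplication by $m_i$. The projection $M_i\to T/G_i=T$ is a bundle with structure group $G_i$, and its fiber over $0$ is $X$. It induces a commutative square
\begin{equation}\label{eq:square}
\begin{array}{ccc}
Z_i&\longrightarrow&ET\times T\\
\downarrow&&\downarrow\\
Y_i&\longrightarrow&BG_i.
\end{array}
\end{equation}

\subsection{A cdga attached to a sequence of spaces}
Let $R=\prod_i\ZZ$. The unit of the ring $\prod_i\ZZ/m_i$ has infinite additive order, so $(\prod_i\ZZ/m_i)\otimes\QQ\neq 0$. A residue field of the latter ring has characteristic zero and at most the cardinality of $\CC$, so it embeds in $\CC$. This gives a ring morphism
$$R\to\CC\quad\text{which sends the sequence $(m_i)$ to $0$.}$$
We fix it from now on.

If the abelian groups $P_i$ are torsion free, then $P=\prod_iP_i$ is flat over $R$. Indeed, a finitely generated ideal of $R$ is of the form $aR$. It is isomorphic to $eR$, where $e$ is the idempotent with the same support as $a$. The map $aR\otimes_RP\to P$ is thereby identified with multiplication by $a$ on $eP$, which is injective.

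So, for any sequence of complexes $P_i^*$ of torsion free groups, the product complex has flat terms and flat coboundaries. The K\"unneth formula \cite[Theorem 3.6.1]{We} gives a natural exact sequence
\begin{multline}\label{eq:UCT}
0\to\Big(\prod_iH^q(P_i^*)\Big)\otimes_R\CC\to H^q\Big(\Big(\prod_iP_i^*\Big)\otimes_R\CC\Big)\\
\to\Tor_1^R\Big(\prod_iH^{q+1}(P_i^*),\CC\Big)\to 0.
\end{multline}
In particular, a sequence of quasi-isomorphisms of such complexes induces a quasi-isomorphism after taking the product and tensoring with $\CC$.

Let $W=(W_i)$ be a sequence of spaces. Using integral singular cochains, put
$$\cC^q(W)=\Big(\prod_iC^q(W_i)\Big)\otimes_R\CC.$$
With the pointwise product of functions on singular simplices, $\cC^\bullet(W)$ is a cosimplicial commutative $\CC$-algebra. Let $A(W)$ be its Thom--Whitney cdga. This consists of the families in $\prod_q\Omega_q\otimes\cC^q(W)$ which are compatible with faces and degeneracies, where $\Omega_q$ is the algebra of polynomial forms on the $q$-simplex. Integration $A(W)\to\cC^*(W)$ is a natural quasi-isomorphism, multiplicative in cohomology \cite[\S\S 2--3]{NA}. We write $\hH^*(W)=H^*(A(W))$.

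We regard a single space as a constant sequence; thus $A(\text{point})=\CC$. Pullback maps are omitted from the notation. Given maps $W_i\to S$ to a fixed space and a subset $U\subseteq S$, we denote by $W_U$ the sequence of preimages of $U$. The following properties hold.

\begin{enumerate}
\item[(A1)] If a space $S$ has finitely generated homology in each degree, then $A(S)$ is naturally quasi-isomorphic to $A_{PL}(S;\CC)$. Indeed, $\prod_iH^q(S)=H^q(S)\otimes R$, and the $\Tor$ term in (\ref{eq:UCT}) vanishes. So the maps of cosimplicial algebras $\cC^\bullet(S)\leftarrow C^\bullet(S)\otimes\CC\to C^\bullet(S;\CC)$ are quasi-isomorphisms.
\item[(A2)] The product map $\hH^*(W)\otimes H^*(T;\CC)\to\hH^*(W\times T)$ is an isomorphism.
\item[(A3)] Given maps $W_i\to S$ and a finite open cover of $S$, the map from $A(W)$ to the total alternating \v Cech complex of the presheaf $U\mapsto A(W_U)$ is a quasi-isomorphism.
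\item[(A4)] There is a natural map $\prod_iH^q(W_i;\ZZ/m_i)\to\hH^q(W)$, through which the natural map $\prod_iH^q(W_i)\to\hH^q(W)$ factors.
\end{enumerate}
Properties (A2) and (A3) follow from the corresponding quasi-isomorphisms of integral cochains, by (\ref{eq:UCT}). Property (A4) holds because $(m_i)$ maps to $0$ in $\CC$, so that $\cC^*(W)=(\prod_iC^*(W_i;\ZZ/m_i))\otimes_R\CC$.

We will adjoin to these algebras free generators whose differentials are given cocycles. The increasing filtration by word length in the new generators shows that this operation preserves quasi-isomorphisms, and also property (A3).

\subsection{From $Y$ to $Z$}
By (A1), there are cocycles $t_1,\dots,t_k\in A^2(BT)$ representing the universal Chern classes, and elements $\eta_j\in A^1(ET)$ with $d\eta_j=t_j$. Write $\Lambda(y)=\Lambda(y_1,\dots,y_k)$ and set $dy_j=t_j$.

\begin{lemma}\label{lemma:YZ}
The map $A(Y)\otimes\Lambda(y)\to A(Z)$ given by $y_j\mapsto\eta_j$ is a quasi-isomorphism.
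\end{lemma}
\begin{proof}
Fix $a\geq 1$ and let $S=(\CC P^a)^k\subset BT$. Let $U$ be a contractible open subset of $S$. Then $ET|_U\cong U\times T$ and $Z_U\cong Y_U\times T$. Moreover $t_j=du_j$ for some $u_j\in A^1(U)$, so $A(Y_U)\otimes\Lambda(y)$ is freely generated over $A(Y_U)$ by the cocycles $y_j-u_j$.

The images $\eta_j-u_j$ of these cocycles come from $U\times T$. On a fiber they restrict to classes which transgress to the $[t_j]$, and hence to a basis of $H^1(T;\CC)$. By (A2), the map $A(Y_U)\otimes\Lambda(y)\to A(Z_U)$ is a quasi-isomorphism. Applying (A3) to a finite good cover of $S$, we get the same conclusion with $S$ in place of $U$.

The inclusions $(Y_i)_S\to Y_i$ and $(Z_i)_S\to Z_i$ are $2a$-connected for all $i$. By (\ref{eq:UCT}) they induce isomorphisms on $\hH^q$ for $q\leq 2a-2$. The lemma follows by letting $a\to\infty$.
\end{proof}

\subsection{From $M$ to $X$}
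Choose cocycles $\theta_1,\dots,\theta_k\in A^1(T)$ representing the standard basis of $H^1(T)$. Write $\CC[x]=\CC[x_1,\dots,x_k]$, with $\deg x_j=0$, and form the cdga $A(M)\otimes\CC[x]$ with $dx_j=\theta_j$. The $\theta_j$ vanish on the fiber $X$ over $0\in T$. So restricting to this fiber and setting $x_j=0$ is a morphism of cdgas.

\begin{lemma}\label{lemma:MX}
This morphism $A(M)\otimes\CC[x]\to A(X)$ is a quasi-isomorphism.
\end{lemma}
\begin{proof}
Let $U\subset T$ be open and contractible, and choose $g_j\in A^0(U)$ with $dg_j=\theta_j$. The elements $x_j-g_j$ are cocycles, so
$$H^q(A(M_U)\otimes\CC[x])=\hH^q(M_U)\otimes\CC[x_1-g_1,\dots,x_k-g_k].$$
As $U$ varies, both factors form local systems on $T$. The first one is constant with fiber $\hH^q(X)$, by (\ref{eq:UCT}) and because each $G_i$ acts trivially on $H^*(X)$. The second one has fiber $\CC[x]$. Its monodromy is translation by the periods of the $\theta_j$, so that, up to sign, the $j$-th generator of $\pi_1(T)=\ZZ^k$ adds $1$ to $x_j$.

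On polynomials in one variable, the operator $f(x)\mapsto f(x+1)-f(x)$ is surjective, and its kernel consists of the constants. By the K\"unneth formula, $H^u(\ZZ^k;\CC[x])$ vanishes for $u>0$ and consists of the constants for $u=0$.

Now apply (A3) to a finite good cover of $T$. The \v Cech spectral sequence has $E_2^{u,q}=\hH^q(X)\otimes H^u(\ZZ^k;\CC[x])$. So, if $U$ is a member of the cover containing $0$, restriction maps $H^q(A(M)\otimes\CC[x])$ isomorphically onto $\hH^q(M_U)\otimes 1$. This in turn maps isomorphically onto $\hH^q(X)$.
\end{proof}

\subsection{Conclusion of the proof}
The right hand map in (\ref{eq:square}) has connected fibers. It therefore induces a surjection $\ZZ^k\to(\ZZ/m_i)^k$ on fundamental groups, and an isomorphism on $H^1(\,\cdot\,;\ZZ/m_i)$. By (A4), the class of $\theta_j$ in $\hH^1(Z)$ comes from $\hH^1(Y)$. So there are cocycles $s_j\in A^1(Y)$ and elements $f_j\in A^0(Z)$ such that $s_j=\theta_j+df_j$ in $A(Z)$. Define
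$$B=A(Y)\otimes\CC[x'_1,\dots,x'_k],\qquad \deg x'_j=0,\quad dx'_j=s_j.$$
Sending $x_j'$ to $x_j+f_j$ and using Lemmas \ref{lemma:YZ} and \ref{lemma:MX}, we get quasi-isomorphisms
$$B\otimes\Lambda(y)\longrightarrow A(Z)\otimes\CC[x]\longleftarrow A(M)\otimes\CC[x]\longrightarrow A(X).$$
The middle one is induced by the homotopy equivalences $Z_i\to M_i$. In view of (A1), it remains to check that $\dim H^*(B)<\infty$.

In the spectral sequence (\ref{eq:Leray}) for $G_i$, the sheaves $\mathcal R^v$ with $v>0$ are killed by $C!$, and $\dim X/G_i\leq n$. So $(C!)^{n+1}$ kills $H^q(Y_i)$ for all $q>n$ and all $i$. By (\ref{eq:UCT}), $\hH^q(Y)=0$ for $q>n$. Filtering $B$ by the degree in $x'$, we get $H^q(B)=0$ for $q>n$.

Finally, if all the spaces $H^q(B_j)$ are finite dimensional, then so are all the $H^q(B_{j-1})$, by (\ref{eq:Gysin}) and induction on $q$. Since $H^*(B_k)\simeq H^*(X;\CC)$, each $H^q(B)$ is finite dimensional. Hence $k\leq\rk(X)$. \qed

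\section{Proof of Theorem \ref{thm:free}}\label{s:free}

The case $k=0$ is trivial. Suppose that the theorem fails for some $k\geq 1$, $n$ and $b$. Then there are powers $q_i\to\infty$ of primes $p_i$, and free actions of $G_i=(\ZZ/q_i)^k$ on spaces $Y_i$ as in the statement, such that
\begin{equation}\label{eq:vanishing}
H^v(Y_i;\FF_{p_i})=0\qquad\text{for all }v\geq k.
\end{equation}

\subsection{Two spectral sequences}
Let $\gamma_1,\dots,\gamma_k$ be the standard generators of $\ZZ^k$, and put $z_j=\gamma_j-1$ in the group ring. For $a\geq 1$ consider the $\ZZ^k$-modules
$$P_{i,a}=\FF_{p_i}[z_1,\dots,z_k]/(z_1^a,\dots,z_k^a).$$
Multiplication by $z_1\cdots z_k$ gives injections $P_{i,a}\to P_{i,a+1}$. Since $z_j^{q_i}=\gamma_j^{q_i}-1$, the action of $\ZZ^k$ on $P_{i,a}$ factors through $G_i$ when $a\leq q_i$. We only consider such $a$.

Let $\ZZ^k$ act on $Y_i$ through $G_i$, and let $M_i=Y_i\times_{\ZZ^k}\RR^k$. The projection $M_i\to\RR^k/\ZZ^k$ is a bundle with fiber $Y_i$. As $G_i$ acts freely, the projection $M_i\to Y_i/G_i$ is a principal bundle for the torus $\RR^k/q_i\ZZ^k$. The local system on $M_i$ defined by $P_{i,a}$ is pulled back from each of the two bases. So there are Leray spectral sequences, compatible with the maps $P_{i,a}\to P_{i,a+1}$,
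\begin{align}
H^u(\ZZ^k;H^v(Y_i;\FF_{p_i})\otimes P_{i,a})&\Longrightarrow H^{u+v}(M_i;P_{i,a}),\label{eq:ss1}\\
H^u(Y_i/G_i;P_{i,a})^{\oplus\binom kv}&\Longrightarrow H^{u+v}(M_i;P_{i,a}).\label{eq:ss2}
\end{align}

\subsection{Passing to the limit}
Suppose given abelian groups $V_{i,a}$ for $a\leq q_i$, and maps $V_{i,a}\to V_{i,a+1}$ for $a<q_i$. Define
$$\lL(V_{i,a})=\varinjlim_a\Big(\prod_iV_{i,a}\Big/\bigoplus_iV_{i,a}\Big).$$
This makes sense because, for each $a$, only finitely many $i$ are missing. The functor $\lL$ is exact, so it transforms (\ref{eq:ss1}) and (\ref{eq:ss2}) into first quadrant spectral sequences converging to $L^*:=\lL(H^*(M_i;P_{i,a}))$.

\begin{lemma}
We have $L^j=0$ for all $j\geq k$.
\end{lemma}
\begin{proof}
The groups $H^*(\ZZ^k;P_{i,a})$ are computed by the tensor product of $k$ copies of the complex
$$\FF_{p_i}[z]/(z^a)\xrightarrow{\ z\ }\FF_{p_i}[z]/(z^a).$$
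On each copy the transition map is multiplication by $z$, which induces zero on $H^1$. So the transition maps vanish on $H^u(\ZZ^k;P_{i,a})$ for $u>0$, and $\lL(H^u(\ZZ^k;P_{i,a}))=0$.

Since $G_i$ is a $p_i$-group, $H^v(Y_i;\FF_{p_i})$ has an invariant filtration with $b$ steps whose quotients are zero or the trivial module $\FF_{p_i}$. The number $b$ does not depend on $i$. Hence the long exact sequences show that $\lL$ kills the terms of (\ref{eq:ss1}) with $u>0$. The terms with $v\geq k$ vanish by (\ref{eq:vanishing}).
\end{proof}

\begin{lemma}
We have $L^j\neq 0$ for some $j\geq k$.
\end{lemma}
\begin{proof}
Let $F^u=\lL(H^u(Y_i/G_i;P_{i,a}))$. Then $F^u=0$ for $u>n$, because $\dim Y_i/G_i\leq n$. On the other hand $F^0\neq 0$, because $P_{i,1}=\FF_{p_i}$ has a nonzero global section and the transition maps are injective on sections.

Let $u$ be maximal with $F^u\neq 0$. After applying $\lL$ to (\ref{eq:ss2}), the entry in position $(u,k)$ is $F^u$. All entries in later columns or higher rows vanish. So this entry survives, and $L^{u+k}\neq 0$.
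\end{proof}

The two lemmas contradict each other, and Theorem \ref{thm:free} follows. \qed

\section{Proofs of the remaining results}\label{s:main}

\subsection{Proof of Theorem \ref{thm:WLS}}
Suppose that $k>e(X)$. The subgroup $G=\mu(\ZZ/m)^k$ acts trivially on $H^*(X)$. It is isomorphic to $(\ZZ/m')^k$, where $m$ divides $\mu m'$.

By Lemma \ref{lemma:image}, the image of $\epsilon\sigma\rho$ can be generated by fewer than $k$ elements. So the kernel of $\epsilon\sigma\rho$ is not contained in $pG$ for any prime $p$ dividing $m'$. It therefore contains an element $g$ of order $m'$. Applying Lemma \ref{lemma:kernel} to $\epsilon\sigma g$, we find that $m'$ divides $\epsilon\sigma\delta(l\delta)^hc^{h+1}$. Hence $m$ divides $N(X)c^{h+1}$. \qed

\subsection{Bounds on $\rk$, and proof of Corollary \ref{cor:elliptic}}
The following estimates are known for torus actions \cite{AH,Hal77,LO}. We check that they hold for $\rk$.

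\begin{lemma}\label{lemma:rk}
Let $X$ be a compact connected ENR of dimension $n$.
\begin{enumerate}
\item We have $\rk(X)\leq n$. If equality holds, then $H^*(X;\CC)\simeq H^*(T^n;\CC)$ as algebras.
\item If $X$ is simply connected and $\pi_*(X)\otimes\QQ$ is finite dimensional, then $\rk(X)\leq\dim\pi_{\rm odd}(X)\otimes\QQ-\dim\pi_{\rm even}(X)\otimes\QQ$.
\item If $X$ is a WLS manifold, then $\rk(X)\leq e(X)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Take a model (\ref{eq:model}) with $k=\rk(X)$.

(1) We saw after (\ref{eq:Gysin}) that $u+k\leq n$, where $u$ is the top degree of $H^*(B)$. If $k=n$, then $H^*(B)=\CC$. So the $t_j$ are exact, and $H^*(B_k)\simeq\Lambda(y)$.

(2) Let $\CC[t]\otimes\Lambda V\to B$ be a minimal relative Sullivan model of $\CC[t]=\CC[t_1,\dots,t_k]\to B$ \cite[\S 14]{FHT}. There are quasi-isomorphisms
$$\Lambda V\longleftarrow\CC[t]\otimes\Lambda V\otimes\Lambda(y)\longrightarrow B\otimes\Lambda(y).$$
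So $\Lambda V$ is the minimal model of $X$ over $\CC$, and $V\simeq\Hom(\pi_*(X),\CC)$. Thus $\CC[t]\otimes\Lambda V$ is a finitely generated simply connected Sullivan algebra with finite dimensional cohomology. By Halperin's theorem (\cite{Hal77}, \cite[\S 32]{FHT}), which holds over any field of characteristic zero, such an algebra has no more even generators than odd ones. That is, $k+\dim V^{\rm even}\leq\dim V^{\rm odd}$.

(3) For $v\in\CC^k$, the operator $\sum_jv_j\,\partial/\partial y_j$ induces a derivation $D_v$ of $H^*(B_k)=H^*(X;\CC)$. By Lemma \ref{lemma:split}, it suffices to show that $D_v$ is nonzero on $H^1(X;\CC)$ when $v\neq 0$.

Suppose otherwise. After a linear change of the $y_j$ we may assume that $D_v$ is induced by $\partial/\partial y_k$. The computation (\ref{eq:Blanchard}) and Poincar\'e duality give $D_v\lambda=0$. Up to sign, $D_v$ is the composition $H^q(B_k)\to H^{q-1}(B_{k-1})\to H^{q-1}(B_k)$ of two maps in (\ref{eq:Gysin}), and the second one is injective for $q\leq 2$. So $H^1(X;\CC)$ and $\lambda$ lie in the image of the algebra $H^*(B_{k-1})$. But $H^n(B_{k-1})=0$, which contradicts the WLS condition.
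\end{proof}

Corollary \ref{cor:elliptic} follows from (2) and Theorem \ref{thm:general}.

\subsection{Proof of Corollary \ref{cor:equivalence}}
If $T^k$ acts on a compact ENR with finite stabilizers, then their orders are bounded, by the slice theorem. So $T^k[p]$ acts freely for all large primes $p$. Hence (C) implies (H).

Assume (H). Let $X$ be simply connected, $k=\rk(X)$ and $b=\sum_jb_j(X;\QQ)$. By Theorem \ref{thm:general} it suffices to show that $b\geq 2^k$. We descend from $\CC$ to $\QQ$ by specialization and restriction of scalars.

Take a model (\ref{eq:model}). By (\ref{eq:Gysin}), $H^0(B)=\CC$ and $H^1(B)=0$. Replacing $B$ by the quotient of its minimal model by an acyclic ideal, we may assume that $B$ is finite dimensional, with $B^0=\CC$ and $B^1=0$.

Then $B$ and the $t_j$ are defined over a finitely generated $\QQ$-subalgebra of $\CC$. Enlarge this subalgebra by inverting, for each differential of $B\otimes\Lambda(y)$, a nonzero minor of maximal size. Reducing modulo a maximal ideal, we get a cdga $B'\otimes\Lambda(y)$ over a number field $K$, with the same Betti numbers as $X$.

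Let $\nu=[K:\QQ]$ and let $K'$ be a Galois closure of $K$. Form the tensor product, over $K'$, of the $\nu$ cdgas obtained from $B'\otimes\Lambda(y)$ through the embeddings $K\to K'$. The Galois group of $K'/\QQ$ acts on it semilinearly, permuting the factors. By Galois descent, the invariants form a cdga $B''\otimes\Lambda V$ over $\QQ$. Here $B''$ is finite dimensional and simply connected, $V$ has degree one and dimension $k\nu$, and $dV\subseteq B''$.

The cohomology of $B''\otimes\Lambda V$ has total dimension $b^\nu$ and vanishes in degree one. In particular $d$ embeds $V$ in $H^2(B'')$.

By Sullivan's realization theorem \cite{FHT}, $B''$ is a model of a finite simply connected complex $W$. Let $E\to W$ be the principal $T^{k\nu}$-bundle whose Chern classes form a basis of $V\cap H^2(W)$. This subgroup is a direct summand of $H^2(W)=\Hom(\pi_2(W),\ZZ)$, so $E$ is simply connected. It is a compact ENR with model $B''\otimes\Lambda V$. By (H), $b^\nu\geq 2^{k\nu}$. \qed

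\subsection{Proof of Theorem \ref{thm:discsym}}
Let $X$ be a closed connected $n$-manifold, and let $r=\discsym(X)$. For (1) we may assume that $r\geq 1$. The largest prime power dividing $m$ tends to infinity with $m$. So there are powers $q_i\to\infty$ of primes $p_i$, and effective actions of $G_i=(\ZZ/q_i)^r$ on $X$.

As in \cite{Mu2021,Mu2025}, we separate a part of $G_i$ which has a fixed point from a part which acts nearly freely. Let $s\in\{0,\dots,r\}$ be maximal with the following property: there are arbitrarily large $q$ such that, for some $i$, $q$ divides $q_i$ and some stabilizer in $G_i$ contains a copy of $(\ZZ/q)^s$. By maximality, there is an integer $c\geq 2$ such that
\begin{equation}\label{eq:maximal}
\text{no stabilizer contains a copy of $(\ZZ/q)^{s+1}$ with $q>c$.}
\end{equation}

Put $k=r-s$. Pass to a subsequence, replace each $G_i$ by a suitable $G_i[q]$, and rename $q$ as $q_i$. A subgroup of $(\ZZ/q)^r$ isomorphic to $(\ZZ/q)^s$ is a direct summand. So we may assume, keeping (\ref{eq:maximal}) and $q_i\to\infty$, that $q_i>c$ and
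$$G_i=H_i\oplus L_i,\qquad H_i\simeq(\ZZ/q_i)^s,\qquad L_i\simeq(\ZZ/q_i)^k,\qquad X^{H_i}\neq\emptyset.$$

\begin{lemma}\label{lemma:first}
We have $k\leq n-2s$.
\end{lemma}
\begin{proof}
Fix $i$ and write $p=p_i$ and $H=H_i$. In this proof, cohomology has coefficients in $\FF_p$.

For $K\leq H$, the components of $X^K$ are $\ZZ/p$-cohomology manifolds \cite[Chap.~V, Theorem 2.2]{Bo}. For each $x\in X^H$ there is a faithful real representation $V$ of $H$ such that $\dim V^K=\dim_xX^K$ for all $K\leq H$. This follows from a theorem of Dotzel and Hamrick \cite{DH}; see Lemma 3.1 and the proof of Theorem 3.2 in \cite{Mu2022}.

Since $q_i\geq 3$, the group $H[p]\simeq(\ZZ/p)^s$ is contained in $2H$. So it acts trivially on the one dimensional summands of $V$. On each two dimensional irreducible summand it acts through a cyclic group. By faithfulness there are at least $s$ summands of the latter kind, so $\dim_xX^H\leq n-2s$. Hence
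$$H^j(X^H)=0\qquad\text{for }j>n-2s.$$

Next, if $\Gamma\simeq\ZZ/p$ acts on a compact metrizable space $F$ with $\dim F\leq n$, then Smith theory \cite[Chap.~III, \S 7]{Br} gives, for every $j$,
$$\dim H^j(F/\Gamma,F^\Gamma)+\sum_{v\geq j}\dim H^v(F^\Gamma)\leq\sum_{v\geq j}\dim H^v(F).$$
Applying this repeatedly we get $\dim H^*(X^H)\leq\dim H^*(X)$, which is bounded independently of $p$. The inequality also implies that $\dim H^j(F/\Gamma)\leq\sum_{v\geq j}\dim H^v(F)$. So dividing by $\Gamma$ multiplies the total Betti number by at most $n+1$, and preserves the vanishing of cohomology above any given degree.

Let $c_i$ be the largest power of $p$ not exceeding $c$, and define
$$Y_i=X^H/L_i[c_i].$$
The $p$-group $L_i[c_i]$ has order at most $c^k$. By the above, $\dim Y_i\leq n$, the total Betti number of $Y_i$ is bounded independently of $i$, and $H^j(Y_i)=0$ for $j>n-2s$.

Suppose that $g\in L_i$ has order $q$ and fixes a point of $X^H$. The stabilizer of this point contains $H\oplus\langle g\rangle$, and hence a copy of $(\ZZ/q)^{s+1}$. By (\ref{eq:maximal}), $g\in L_i[c_i]$. It follows that $L_i/L_i[c_i]\simeq(\ZZ/(q_i/c_i))^k$ acts freely on $Y_i$. For large $i$, Theorem \ref{thm:free} now gives $k\leq n-2s$.
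\end{proof}

\begin{lemma}\label{lemma:second}
We have $k\leq\rk(X)$.
\end{lemma}
\begin{proof}
We may assume that $k\geq 1$. We use a theorem of Csik\'os, Mundet i Riera, Pyber and Szab\'o \cite[Theorem 1.3]{CMPS}: there is an integer $C_0=C_0(X)$ such that any finite $p$-group acting on $X$ has a subgroup, containing its center, whose action has at most $C_0$ distinct stabilizers. As $G_i$ is abelian, its own action has at most $C_0$ stabilizers.

Fix $i$, and let $S\leq G_i$ be a stabilizer. For a suitable basis $e_1,\dots,e_r$ of $G_i$, the group $S$ is a direct sum of subgroups of the $\langle e_j\rangle$. By (\ref{eq:maximal}), at least $k$ of the summands have order at most $c$. Projecting to these coordinates gives a surjection $\Phi_S:G_i\to(\ZZ/q_i)^k$ with $c!\,\Phi_S(S)=0$. Represent it, in the standard bases, by an integer $k\times r$ matrix.

For an $r\times k$ matrix $U$ of indeterminates, put
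$$f(U)=\prod_S\det(\Phi_SU),$$
where $S$ runs over the stabilizers. This polynomial is nonzero modulo $p_i$, because each $\Phi_S$ has a right inverse modulo $p_i$. It has degree at most $C_0$ in each of its $rk$ variables.

Let $C_1=(C_0!)^{rk}$. By Lagrange interpolation, the coefficients of $C_1f$ are integer combinations of the values of $f$ on $\{0,\dots,C_0\}^{rk}$. So there is an integer matrix $U$ such that the $p_i$-adic valuation of $f(U)$ is at most that of $C_1$. The same then holds for each factor $\det(\Phi_SU)$.

Let $(\ZZ/q_i)^k$ act on $X$ through $U:(\ZZ/q_i)^k\to G_i$. If $w$ fixes a point, then $Uw\in S$ for some $S$. Hence $c!\,\Phi_SUw=0$, so $c!\det(\Phi_SU)w=0$, and so $c!\,C_1w=0$. The stabilizers of this action therefore have order at most $(c!\,C_1)^k$, a bound independent of $i$. The lemma follows from Theorem \ref{thm:general}.
\end{proof}

The two lemmas give
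$$2r=(k+2s)+k\leq n+\rk(X).$$
Together with Lemma \ref{lemma:rk}(1), this proves statement (1).

Now suppose that $\discsym(X)=n$. Then $\rk(X)=n$. By Lemma \ref{lemma:rk}(1), $X$ is orientable and has $n$ integral classes of degree one with nonzero product. So it admits a map of nonzero degree to $T^n$. For such manifolds, \cite[Theorem 1.3(2)]{Mu2021} states that $\discsym(X)=n$ implies that $H^*(X)\simeq H^*(T^n)$ as rings and that the universal abelian cover of $X$ is acyclic.

Let $\pi=\pi_1(X)$, let $\pi'\leq\pi$ have finite index, and let $X'\to X$ be the corresponding covering. By \cite[Theorem 1.12]{Mu2021}, $\discsym(X')\geq\discsym(X)$, so $\discsym(X')=n$ by (1). The previous paragraph then gives $H_1(X')\simeq\ZZ^n\simeq H_1(X)$. The map $H_1(X')\to H_1(X)$ has finite cokernel, and so it is injective. In other words,
$$\pi'\cap[\pi,\pi]=[\pi',\pi'].$$
Let $\phi$ be a morphism from $\pi$ to a finite group, and let $g\in[\pi,\pi]$. Take $\pi'=\phi^{-1}(\langle\phi(g)\rangle)$. Then $g\in[\pi',\pi']$, and $\phi(\pi')$ is cyclic, so $\phi(g)=1$. This completes the proof of (2).

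Finally, $[\pi,\pi]$ is perfect, because it is the fundamental group of an acyclic space. Let $\phi$ be a morphism from $\pi$ to a group which has a solvable normal subgroup $S$ of finite index. By (2), $\phi([\pi,\pi])$ is a perfect subgroup of $S$, and so it is trivial. Hence, if $\pi$ is residually virtually solvable, then $\pi\simeq\ZZ^n$. The universal cover of $X$ is then acyclic, hence contractible, so $X$ is homotopy equivalent to $T^n$. By the topological rigidity of tori (see \cite[Corollary 1.6]{Mu2021} and the references there), $X$ is homeomorphic to $T^n$. This proves (3). \qed

\begin{thebibliography}{99}

\bibitem{AH} C. Allday, S. Halperin, Lie group actions on spaces of finite rank, {\it Quart. J. Math. Oxford} {\bf 29} (1978), 63--76.

\bibitem{AP} C. Allday, V. Puppe, {\it Cohomological methods in transformation groups}, Cambridge Univ. Press, 1993.

\bibitem{Bl} A. Blanchard, Sur les vari\'et\'es analytiques complexes, {\it Ann. Sci. \'Ecole Norm. Sup.} {\bf 73} (1956), 157--202.

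\bibitem{Bo} A. Borel, {\it Seminar on transformation groups}, Ann. of Math. Studies 46, Princeton Univ. Press, 1960.

\bibitem{Br} G.E. Bredon, {\it Introduction to compact transformation groups}, Academic Press, 1972.

\bibitem{Ca} G. Carlsson, Free $(\ZZ/2)^k$-actions and a problem in commutative algebra, Lecture Notes in Math. 1217, Springer, 1986, 79--83.

\bibitem{CMPS} B. Csik\'os, I. Mundet i Riera, L. Pyber, E. Szab\'o, On the number of stabilizer subgroups in a finite group acting on a manifold, arXiv:2111.14450.

\bibitem{DH} R.M. Dotzel, G.C. Hamrick, $p$-group actions on homology spheres, {\it Invent. Math.} {\bf 62} (1981), 437--442.

\bibitem{En} R. Engelking, {\it Dimension theory}, North-Holland, 1978.

\bibitem{FHT} Y. F\'elix, S. Halperin, J.-C. Thomas, {\it Rational homotopy theory}, Graduate Texts in Math. 205, Springer, 2001.

\bibitem{Hal77} S. Halperin, Finiteness in the minimal models of Sullivan, {\it Trans. Amer. Math. Soc.} {\bf 230} (1977), 173--199.

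\bibitem{Hal85} S. Halperin, Rational homotopy and torus actions, in {\it Aspects of topology}, London Math. Soc. Lecture Note Ser. 93, 1985, 293--306.

\bibitem{Hanke} B. Hanke, The stable free rank of symmetry of products of spheres, {\it Invent. Math.} {\bf 178} (2009), 265--298.

\bibitem{IW} S.B. Iyengar, M.E. Walker, Examples of finite free complexes of small rank and small homology, {\it Acta Math.} {\bf 221} (2018), 143--158.

\bibitem{LO} G. Lupton, J. Oprea, Cohomologically symplectic spaces: toral actions and the Gottlieb group, {\it Trans. Amer. Math. Soc.} {\bf 347} (1995), 261--288.

\bibitem{Mu2021} I. Mundet i Riera, Discrete degree of symmetry of manifolds, arXiv:2112.05599.

\bibitem{Mu2022} I. Mundet i Riera, Jordan property for homeomorphism groups and almost fixed point property, arXiv:2210.07081.

\bibitem{Mu2023} I. Mundet i Riera, Actions of large finite groups on manifolds, arXiv:2303.07784.

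\bibitem{Mu2025} I. Mundet i Riera, Finite abelian group actions on weakly Lefschetz cohomologically symplectic manifolds, arXiv:2507.22525.

\bibitem{NA} V. Navarro Aznar, Sur la th\'eorie de Hodge--Deligne, {\it Invent. Math.} {\bf 90} (1987), 11--76.

\bibitem{V} K. VandeBogert, Carlsson's conjecture and the generalized total rank conjecture in characteristic two, arXiv:2607.22844.

\bibitem{We} C.A. Weibel, {\it An introduction to homological algebra}, Cambridge Univ. Press, 1994.

\end{thebibliography}

\end{document}
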